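# Automatic continuity, comparison and homological finiteness for real spherical pairs

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $H$ be a real spherical subgroup of a real reductive group $G$. We prove that the $H$-homology of every Casselman–Wallach representation of $G$ is finite-dimensional in all degrees. If $H$ is stable under the Cartan involution, we prove that it equals the homology of the underlying Harish-Chandra module. In particular, invariant linear forms and symmetry breaking operators on Harish-Chandra modules are automatically continuous. For non-reductive spherical $H$ we show that the comparison conjecture is false.

## 1. Introduction

Let $\mathbf G$ be a connected reductive group over $\mathbb R$ and $\mathbf H$ a connected algebraic subgroup. Let $G,H$ be the identity components of their groups of real points. Fix a Cartan involution $\theta$ and put $K=G^\theta$. Let $K_H$ be a maximal compact subgroup of $H$, equal to $K\cap H$ if $H$ is $\theta$-stable. The subgroup $H$ is *real spherical* if a minimal parabolic subgroup has an open orbit on $G/H$.

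Let $V$ be a Harish-Chandra module and $V^\infty$ its Casselman–Wallach globalization. Let $\chi$ be a character of $H$ of moderate growth, that is, unitary on the unipotent radical. There are natural maps
$$
H_i(\mathfrak h,V\otimes\chi)\to H_i(\mathfrak h,V^\infty\otimes\chi),\qquad
H_i(\mathfrak h,K_H;V\otimes\chi)\to H_i(\mathfrak h,K_H;V^\infty\otimes\chi),\tag{1.1}
$$
the second for $\theta$-stable $H$. The last space is the Schwartz homology of Chen and Sun [CS], which underlies archimedean Ext-branching laws.

### Previous results

*Finiteness.* For real spherical $H$, the smooth homology is finite-dimensional in degree $0$ [KO, AGKL]. Higher degrees were known in special cases, such as Whittaker models [CHM]. Wu and Zhang [WZ] treated $(\mathrm{GL}_{n+1}\times \mathrm{GL}_n,\mathrm{GL}_n)$. They note that no general archimedean analogue of the $p$-adic theorem of Aizenbud and Sayag [AS] was available. Li [Li] proved finiteness on the algebraic side for reductive spherical $H$, and left the smooth side open.

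*Automatic continuity.* Every $\mathfrak h$-invariant linear form on $V$ is continuous if $H$ is maximal unipotent (Casselman; see [BK]) or a $\theta$-stable symmetric subgroup [BaD, BrD]. Kobayashi [Ko, Remark 10.2] raised the question for symmetry breaking operators. Frahm and Ørsted [FØ] proved cases of it in real rank one.

*Comparison.* Casselman's comparison conjecture for nilradicals is known for minimal parabolic subgroups [HT, BO, LLY]. Xiao and Yu [XY] recently proved it for all parabolic subgroups, and they report an independent proof by Xue. Aizenbud, Gourevitch, Krötz and Liu [AGKL] state the conjecture that the first map in (1.1) is an isomorphism for every real spherical $H$. Li [Li] asks the same of the second map for reductive spherical $H$, and proves it for $G=\mathrm{SL}_2$.

### New results

**Theorem A.** *Let $H$ be $\theta$-stable. The following are equivalent.*

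1. *$H$ is real spherical.*
2. *For every $V$, every $\mathfrak h$-invariant linear form on $V$ extends continuously to $V^\infty$.*
3. *For all $V,\chi,i$, the maps (1.1) are isomorphisms of finite-dimensional spaces.*

**Theorem B.** *Let $H$ be real spherical, not necessarily reductive. Then $H_i(\mathfrak h,V^\infty\otimes\chi)$ and $H_i(\mathfrak h,K_H;V^\infty\otimes\chi)$ are finite-dimensional and Hausdorff for all $V,\chi,i$.*

Thus Prasad's Euler–Poincaré characteristic is defined for all real spherical models, including Bessel and Shalika models.

**Theorem C.** *There is a solvable spherical subgroup $H\subset \mathrm{SL}_2(\mathbb R)^3$ such that, for every choice of $K$, some irreducible Harish-Chandra module has a discontinuous $\mathfrak h$-invariant linear form.*

So the conjecture of [AGKL] holds for $\theta$-stable $H$ and fails in general.

Theorems A and B extend to disconnected real reductive groups by taking invariants under component groups. This gives the following.

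**Corollary D.** *Let $G'\subset G$ be $\theta$-stable, with $(G\times G')/\operatorname{diag}G'$ real spherical. For Harish-Chandra modules $V$ of $G$ and $V'$ of $G'$,*
$$
\operatorname{Ext}^i_{G'}\big(V^\infty\widehat\otimes (V'^{\vee})^\infty,\mathbb C\big)\cong\operatorname{Ext}^i_{\mathfrak g',K'}(V,V'),
$$
*and these spaces are finite-dimensional. In particular $\operatorname{Hom}_{G'}(V^\infty,V'^\infty)=\operatorname{Hom}_{\mathfrak g',K'}(V,V')$.*

Hence the multiplicity one theorems of Sun and Zhu [SZ] hold for $(\mathfrak g',K')$-homomorphisms. The Euler–Poincaré formula and the Ext-vanishing theorem of [WZ] also hold for Harish-Chandra modules.

### Method

The dual of the smooth homology is computed by an elliptic complex of moderate growth functions on $G/H$. The dual of the algebraic homology is computed by their Taylor series along $K/K_H$. We compare the two by a weighted $L^2$ estimate in the style of Carleman and Hörmander.

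The estimate holds if the gradient of the weight is never the real part of a nilpotent covector. The main new point is that, on a real spherical space, the Kempf–Ness function has this property. It holds uniformly, both near $K/K_H$ and at infinity.

## 2. Notation and quoted results

Write $\mathfrak g=\mathfrak k\oplus\mathfrak p$. Let $\langle\,,\rangle$ be a $G$- and $\theta$-invariant symmetric form, positive on $\mathfrak p$ and negative on $\mathfrak k$, extended bilinearly to $\mathfrak g_{\mathbb C}$. *Nilpotent* means ad-nilpotent and in $[\mathfrak g_{\mathbb C},\mathfrak g_{\mathbb C}]$. No nonzero element of $\mathfrak p$ is nilpotent.

Let $P=MAN$ be a minimal parabolic subgroup with $\mathfrak a\subset\mathfrak p$, and let $W$ be the Weyl group of $\mathfrak a$. Let $\mathcal S(G)$ be the algebraic Schwartz space.

Put $X=G/H$. For $x=gH$ put $\mathfrak h_x=\operatorname{Ad}(g)\mathfrak h$. The algebra $\mathfrak g$ acts on functions on $G$ or $X$ by $(Zu)(x)=\frac d{dt}u(e^{-tZ}x)|_{t=0}$. Fix an orthonormal basis $e_j$ of $\mathfrak p$ and put $\nabla u=\sum(e_ju)e_j$.

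Real algebraic representations of $G$ are given inner products $(\,,)$ with $Z^t=-\theta Z$. If $v\ne0$ is $H$-fixed, put $v_x=gv$. Then
$$
\langle\nabla\log|v_x|,Z\rangle=-(Zv_x,v_x)/|v_x|^2\qquad(Z\in\mathfrak g).\tag{2.1}
$$
In particular this gradient is orthogonal to $\mathfrak h_x$.

We use the following facts.

**(F1)** The functor $V\mapsto V^\infty$ is exact, and $V^\infty=\mathcal S(G)V$ [Wa, Ch. 11], [BK].

**(F2)** A real spherical subgroup has finitely many orbits on $G/P$ [KrS].

**(F3)** If $H$ is real spherical, then $X=\Omega A^-X_0$ with $\Omega\subset G$ compact, $A^-\subset A$, and $X_0\subset X$ finite. For $x_0\in X_0$ and $a_n\in A^-$, every limit of $\operatorname{Ad}(a_n)\mathfrak h_{x_0}$ in the Grassmannian is real spherical. This is the polar decomposition; the limits are conjugates of boundary degenerations [KKSS, Theorem 5.13], [KKS, §3].

**(F4)** Under right translation, $\mathcal S(G)\otimes\chi$ is a relatively projective $H$-module. Thus $H_i(\mathfrak h,K_H;\mathcal S(G)\otimes\chi)$ vanishes for $i>0$ and is Hausdorff for $i=0$ [CS].

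**(F5)** If a bounded complex of nuclear Fréchet spaces has Hausdorff homology, or its dual has finite-dimensional cohomology, then its differentials have closed range. In that case homology commutes with duality [CHM, Appendix A].

### Two reductions

The Hochschild–Serre spectral sequence
$$H_q(\mathfrak k_H)\otimes H_p(\mathfrak h,K_H;\,\cdot\,)\Rightarrow H_{p+q}(\mathfrak h,\,\cdot\,)$$
reduces the finiteness and comparison assertions to relative homology.

Next, let $\mathbf T$ be the maximal torus quotient of $\mathbf H$, and let $T=\mathbf T(\mathbb R)^\circ$. Write $d\chi=\nu\circ\mathrm{pr}_{\mathfrak t}+i\psi$, where $\psi$ is the differential of a real algebraic homomorphism $\mathbf H\to\mathbb G_a$. Choose $n\ge1$ such that $n\nu$ integrates to a character $\chi'$ of $T$. Replace $G$ by $G\times T$, $\mathfrak h$ by the graph of $n^{-1}\mathrm{pr}_{\mathfrak t}$, and $V$ by $V\boxtimes\chi'$. This preserves the homology groups, real sphericity and $\theta$-stability.

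Now every algebraic character of $\mathbf H$ has a power that extends to $\mathbf G$. Using Chevalley's theorem, we may therefore assume:

* $\mathbf H$ is the stabilizer of a vector in a real algebraic representation;
* $X$ has a relatively invariant measure;
* $\chi=e^{i\psi}$, with $\psi=0$ if $H$ is reductive.

For $x=gH$, let $\psi_x=-\psi\circ\operatorname{Ad}(g^{-1})\in\mathfrak h_x^*$.

## 3. An elliptic complex

**Lemma 3.1.** *There is a finite resolution $\mathcal P_\bullet\to V$ with $\mathcal P_q=U(\mathfrak g)\otimes_{U(\mathfrak k)}E_q$, where the $E_q$ are finite-dimensional $K$-modules and the differentials have order one. Put $E^q=E_q^*$. The transposed symbol complex $\sigma(\xi):E^q\to E^{q+1}$, linear in $\xi\in\mathfrak p_{\mathbb C}$, is exact unless $\xi$ is nilpotent.*

*Proof.* Take a $K$-stable good filtration $V_n$. For large $n_0$, the graded $S(\mathfrak p)$-module $(\operatorname{gr}V)_{\ge n_0}$ has a linear free resolution [EG].

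Refilter $V$ by $V_{n_0+n}$, $n\ge0$. The new graded module is the direct sum of this truncation and a trivial module in degree $0$. So its minimal $K$-equivariant free resolution is linear. Lift this resolution step by step to a filtered resolution of $V$. The last assertion holds because $\operatorname{gr}V$ is supported on nilpotent elements. ∎

Put $T_i(V)=H_i(\mathfrak g,K;\mathcal S(G)\otimes V)$, using right translation. Call $V$ *good* if $T_i(V)=0$ for $i>0$ and the map $T_0(V)\to V^\infty$, $f\otimes v\mapsto\pi(f)v$, is bijective. This map is always onto, by (F1).

The next statement goes back to Kashiwara and Schmid [KaS]; see also [BO]. Since [KaS] is an announcement, we give a proof from the Fourier theory of $G/K$.

**Proposition 3.2.** *Every Harish-Chandra module is good.*

*Proof.* Let $I(\lambda)$ be the spherical principal series. Let $Q_\nu$ be the quotient of $U(\mathfrak g)/U(\mathfrak g)\mathfrak k$ by the character of $\mathbb D(G/K)$ attached to $I(\nu)$. Assume $\operatorname{Re}\nu$ is strictly dominant. Then $Q_\nu\to I(\nu)$ is onto, by the cyclicity theorem of Kostant and Helgason.

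*Step 1: $Q_\nu$ is good.* A split central factor of $G$ contributes an elementary Koszul resolution of $\mathbb C$, so we assume the centre is compact. By the Kostant–Rallis theorem, $U(\mathfrak g)/U(\mathfrak g)\mathfrak k$ is free over $\mathbb D(G/K)$. So $T_\bullet(Q_\nu)$ is the homology of a Koszul complex on $\mathcal S(G/K)$. Under the Fourier transform
$$\hat f(\lambda)=\pi_\lambda(f)1\in C^\infty(K/M),$$
this is the Koszul complex of the polynomials $p_j(\lambda)-p_j(\nu)$, where the $p_j$ are basic $W$-invariants. Write $H_i(\cdot)$ for this Koszul homology.

We have $\mathcal S(G/K)=\bigcap_{p>0}\mathcal C^p$, where $\mathcal C^p$ is the $L^p$-Schwartz space. Let $A_w(\lambda):I(\lambda)\to I(w\lambda)$ be the intertwining operator normalized by $A_w(\lambda)1=1$.

Eguchi's theorem [Eg, Theorem 4.1.1] describes the Fourier transform of $\mathcal C^p$ for $0<p<2$. It consists of the holomorphic $C^\infty(K/M)$-valued functions $\phi$ on the tube over the interior of $(2/p-1)\operatorname{conv}(W\rho)$ that decrease rapidly with all derivatives and satisfy
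$$\phi(w\lambda)=A_w(\lambda)\phi(\lambda).$$
(Eguchi states this symmetry in the equivalent form using Poisson transforms.)

Given $p$, choose a bounded open box in $\mathfrak a^*$ containing $(2/p-1)\operatorname{conv}(W\rho)$ and $W\operatorname{Re}\nu$. Let $\mathcal O$ be the space of holomorphic $C^\infty(K/M)$-valued functions on the tube over this box that decrease rapidly, locally uniformly in $\operatorname{Re}\lambda$. For small $p'$, the Fourier transform maps $\mathcal C^{p'}$ into $\mathcal O$.

For $\mu$ in the tube, the Koszul complex of the $\lambda_j-\mu_j$ on $\mathcal O$ resolves $C^\infty(K/M)$. Indeed, one divides
$$\phi(\lambda)-e^{(\lambda_1-\mu_1)^2}\phi(\mu_1,\lambda_2,\dots)$$
by $\lambda_1-\mu_1$, and continues with the other variables. The regular sequence $p_j-p_j(\nu)$ defines the reduced scheme $W\nu$. Hence $H_i(\mathcal O)=0$ for $i>0$, and evaluation on $W\nu$ is injective on $H_0(\mathcal O)$.

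On our tube, each $A_w$ has finitely many polar hyperplanes and has polynomial growth once they are cleared. This follows from the functional equation [Wa, §10.1], the rank one factorization and the Gindikin–Karpelevich formula. Each $A_w$ is holomorphic at $\nu$. So there is a polynomial $q$ clearing all these poles, with $q(\nu)=1$ and $q(w\nu)=0$ for $w\ne1$.

By Eguchi's theorem,
$$
J\phi(\lambda)=\sum_{w\in W}(qA_w\phi)(w^{-1}\lambda)
$$
defines a map $\mathcal O\to\mathcal C^p$ commuting with the $p_j$. On Fourier transforms it is multiplication by $\sum_wq(w^{-1}\lambda)$, which acts as $1$ on Koszul homology. Therefore $H_i(\mathcal C^{p'})\to H_i(\mathcal C^p)$ factors through $H_i(\mathcal O)$.

The inclusions between the Fréchet spaces $\mathcal C^p$ have dense image, so the Milnor sequence for inverse limits applies. It shows that $T_i(Q_\nu)=0$ for $i>0$, and that $f\mapsto(\hat f(w\nu))_w$ is injective on $T_0(Q_\nu)$. Since $\hat f(w\nu)=A_w(\nu)\hat f(\nu)$, the composite $T_0(Q_\nu)\to Q_\nu^\infty\to I(\nu)^\infty$ is injective. So $Q_\nu$ is good.

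*Step 2: every irreducible $V$ is a quotient of a good module.* We use the tensoring device from the proof of the Casselman–Wallach theorem. If $B$ is a finite-dimensional algebraic representation, then $Q_\nu\otimes B$ is good by the tensor identity.

The module $V$ is a quotient of some $\operatorname{Ind}_P^G(\varpi\otimes e^\lambda)$ with $\varpi\in\widehat M$. Since $\mathbf G/\mathbf N$ is quasi-affine, the matrix coefficients of $N$-fixed vectors in algebraic representations separate the points of $M$. By Stone–Weierstrass and duality, some $B$ has a $P$-quotient $\varpi\otimes e^{-\mu}$. Tensoring $B$ with even powers of $(\Lambda^{\dim\mathfrak n}\mathfrak g)^*$ makes $\mu$ as dominant as we wish. Then $V$ is a quotient of $Q_{\lambda+\mu}\otimes B$.

*Step 3.* For irreducible $V$, take $0\to V_1\to Q\to V\to0$ with $Q$ good. Surjectivity of $T_0(V_1)\to V_1^\infty$ gives $T_0(V)=V^\infty$. By induction on length this holds for all $V$, so $T_0$ is exact. The long exact sequence now gives $T_i=0$ for $i>0$, by induction on $i$ and on length. ∎

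We use three spaces of functions on $G$:

* $\mathcal T=\mathcal S(G)'$, the tempered distributions;
* $\mathcal A=\mathcal T\cap C^\infty(G)$;
* $\mathcal U$, the smooth functions all of whose left derivatives are $O(\|g\|^n)$ for one fixed $n$.

For $\mathcal F$ among these, let $\mathcal F_H$ be the subspace defined by $u(gh)=\chi(h)u(g)$. Using the left action, put
$$
C^\bullet(\mathcal F)=\operatorname{Hom}_{\mathfrak g,K}(\mathcal P_\bullet,\mathcal F)=(\mathcal F\otimes E^\bullet)^K,\qquad d=\sum_j\sigma(e_j)e_j+\text{const}.
$$
By Lemma 3.1 this is a $G$-invariant elliptic complex on $K\backslash G$. Fix $K$-invariant inner products on the $E^q$.

**Lemma 3.3.** *The inclusions $C(\mathcal U_H)\subset C(\mathcal A_H)\subset C(\mathcal T_H)$ are quasi-isomorphisms. So are the natural maps*
$$
C(\mathcal A_H)\to\operatorname{Tot}C^\bullet\big(\mathfrak h,K_H;C(\mathcal A)\otimes\chi^{-1}\big)\leftarrow C^\bullet\big(\mathfrak h,K_H;(V^\infty\otimes\chi)'\big).\tag{3.1}
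$$
*The second map is induced by the matrix coefficients $g\mapsto\ell(g^{-1}v)$.*

*Proof.* Cutting off a local fundamental solution of $dd^*+d^*d$ gives an invariant parametrix $\Pi$. Then $h=d^*\Pi$ is left convolution with a compactly supported distribution, and $1-dh-hd$ is left convolution with a test function. Thus $h$ preserves $\mathcal U,\mathcal A,\mathcal T$ and commutes with right translations, while $1-dh-hd$ maps $\mathcal T$ into $\mathcal U$.

This proves the first assertion and lets us replace $\mathcal A$ by $\mathcal T$ in (3.1). By duality (F5), the left arrow is then a quasi-isomorphism by (F4), and the right arrow is one by Proposition 3.2. ∎

## 4. Nilpotent covectors

Throughout this section $H$ is real spherical. Let $\Xi(\mathfrak h)\subset\mathfrak g_{\mathbb C}$ be the Zariski closure of $\mathfrak h^\perp\cap\operatorname{Ad}(G)\mathfrak p$. The first lemma adapts the Kashiwara–Ginzburg principle that limits of twisted conormal bundles are isotropic [Gi].

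**Lemma 4.1.** *Let $\xi$ be nilpotent, and let $\gamma(t)$ be a holomorphic curve in $G_{\mathbb C}$ with $\gamma(0)=1$. If $\operatorname{Ad}(\gamma(t))\xi\in\Xi(\mathfrak h)$ for all $t$, then $\langle\xi,\gamma'(0)\rangle=0$.*

*Proof.* On the nilpotent orbit $O$ of $\xi$, define a one-form by $\vartheta_\eta([Z,\eta])=\langle\eta,Z\rangle$. Up to sign, this is the contraction of the Kirillov form with the Euler field. It vanishes on all subvarieties of $O\cap\mathfrak n_{\mathbb C}$, because this intersection is conic and isotropic [CG, Theorem 3.3.7]. It suffices to show that $\vartheta$ vanishes on every irreducible subvariety $S$ of $O\cap\Xi(\mathfrak h)$. One then takes for $S$ the Zariski closure of the curve.

Write $G=\bigcup_jHg_jP$, a finite union by (F2). Let $\Gamma_j\subset G_{\mathbb C}\times(\mathfrak a+\mathfrak n)_{\mathbb C}$ be the closure of the set of points
$$
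(g,\zeta)=(hg_jp,\operatorname{Ad}(p^{-1})\zeta_0),
$$
where $h\in H_{\mathbb C}$, $p\in P_{\mathbb C}$, $\zeta_0\in(\mathfrak a+\mathfrak n)_{\mathbb C}$ and $\operatorname{Ad}(g_j)\zeta_0\perp\mathfrak h$. Put $\mu(g,\zeta)=\operatorname{Ad}(g)\zeta$. The sets $\mu(\Gamma_j)$ are closed because $G_{\mathbb C}/P_{\mathbb C}$ is complete, and they cover $\Xi(\mathfrak h)$.

Let $\lambda$ be the $\mathfrak a$-component of $\zeta$, and put $\omega=\langle\zeta,g^{-1}dg\rangle$. In the above parametrization, $\omega=\langle\lambda,p^{-1}dp\rangle$. The character $\langle\lambda,\cdot\rangle$ of $\operatorname{Lie}P_{\mathbb C}$ vanishes on the Lie algebra of $P_{\mathbb C}\cap g_j^{-1}H_{\mathbb C}g_j$. So it is a linear combination of differentials of algebraic characters $\chi_k$ trivial on that group. Define rational functions on $\Gamma_j$ by $f_k(hg_jp)=\chi_k(p)$. Then
$$
\omega=\sum_k l_k(\lambda)\,d\log f_k\quad\text{on }\Gamma_j,
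$$
with the $l_k$ linear.

We claim that $\omega$ vanishes on every irreducible subvariety $T\subset\Gamma_j\cap\{\lambda=0\}$. This is clear if $T$ is dense in $\Gamma_j$. Otherwise, take the normalized blow-up along $\overline T$ and a prime divisor dominating $T$, with generic local equation $z$. Each $l_k(\lambda)$ is divisible by $z$, and each $d\log f_k$ is a multiple of $dz/z$ plus a regular form. So $\omega$ restricts to zero on the divisor, and hence on $T$.

Choose an irreducible $T\subset\Gamma_j\cap\mu^{-1}(S)$ dominating $S$. On $T$ we have $\zeta\in O\cap\mathfrak n_{\mathbb C}$, and therefore $\mu^*\vartheta=\omega+\zeta^*\vartheta=0$. ∎

**Lemma 4.2.** *Let $\mathfrak h_1$ be a real spherical algebraic subalgebra. Let $\alpha,\beta\in\mathfrak p$ and $Y\in\mathfrak g$, and let $\mathfrak e\subset\mathfrak g$ be a subspace orthogonal to $\alpha$ and $\beta$. Put*
$$\zeta_z=\alpha+z\beta,\qquad\eta(z,Z,t)=\operatorname{Ad}(e^{tY}e^Z)\zeta_z .$$
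*Suppose $\Phi:\mathbb C\times\mathfrak e_{\mathbb C}\times\mathbb C\to\mathfrak e_{\mathbb C}^*$ is holomorphic, is real on real points, and satisfies:*

1. *$\Phi(z,0,0)=0$, and $\Phi(z,Z,t)=0$ implies $\eta(z,Z,t)\perp\mathfrak h_1$;*
2. *$\partial_Z\Phi(z,0,0)=b_0+zb_1$, where $b_0,b_1$ are real symmetric forms and $b_0$ is positive definite.*

*If $\alpha+i\beta$ is nilpotent, then $\langle\alpha,Y\rangle=0$.*

*Proof.* For imaginary $z$, the symmetric form $b_0+zb_1$ has positive definite real part, so it is nondegenerate. The implicit function theorem gives a holomorphic solution $Z(z,t)$ of $\Phi=0$ with $Z(z,0)=0$. It is defined for small $t$ and for $z$ in a connected neighbourhood of the segment $[0,i]$.

For real $(z,t)$ near $0$ the solution is real, so $\eta(z,Z(z,t),t)\in\mathfrak h_1^\perp\cap\operatorname{Ad}(G)\mathfrak p$. By analytic continuation, $\eta(i,Z(i,t),t)\in\Xi(\mathfrak h_1)$. Lemma 4.1 gives
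$$\langle\alpha+i\beta,\;Y+\partial_tZ(i,0)\rangle=0.$$
The second summand lies in $\mathfrak e_{\mathbb C}$ and contributes nothing. Take real parts. ∎

### The Kempf–Ness function

Suppose $H$ is $\theta$-stable. Take a vector $v_0$ with stabilizer $\mathbf H$ in a representation $B$. Put $v=(v_0,v_0)\in B\oplus B^\theta$, scaled so that $|v|=1$. Its stabilizer is $\mathbf H$, and
$$
(Zv,v)=0\qquad(Z\in\mathfrak g).\tag{4.1}
$$
Put $\varphi(x)=|v_x|^2$ and $\mathfrak q=\mathfrak p\cap\mathfrak h^\perp$.

Mostow's decomposition identifies $X$ with $K\times_{K_H}\mathfrak q$, by $(k,Y)\mapsto ke^YH$. Call the zero section $K/K_H$ the *core*. For $0\ne Y\in\mathfrak q$, the function $t\mapsto|e^{tY}v|^2$ is convex and equals $1+2t^2|Yv|^2+O(t^3)$, with $Yv\neq0$. So $\varphi$ is proper. Off the core we have $\varphi>1$ and $\nabla\varphi\ne0$.

For $Y\in\mathfrak q$, define $\alpha_Y\in\mathfrak g$ by $\langle\alpha_Y,Z\rangle=(Zv,Yv)$. For $Z\in\mathfrak k$ we have $2(Zv,Yv)=([Y,Z]v,v)=0$ by (4.1). Hence $\alpha_Y\in\mathfrak p$.

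**Proposition 4.3.**

1. *If $x$ is not in the core and $\beta\in\mathfrak p\cap\mathfrak h_x^\perp$, then $\nabla\varphi(x)+i\beta$ is not nilpotent.*
2. *If $0\ne Y\in\mathfrak q$ and $\beta\in\mathfrak p$ is orthogonal to $\mathfrak h$ and $[\mathfrak h,Y]$, then $\alpha_Y+i\beta$ is not nilpotent.*

*Proof.* (1) By scaling, we may replace $\nabla\varphi(x)$ by the element $\alpha\ne0$ defined by $\langle\alpha,Z\rangle=(Zv_x,v_x)$.

Put $\mathfrak s=\mathfrak h_x\cap\theta\mathfrak h_x$. For $Z\in\mathfrak s$, both $Z$ and $Z^t$ kill $v_x$. So $\langle\alpha,[Z,\mathfrak g]\rangle=0$, which means $[\alpha,\mathfrak s]=0$.

Apply Lemma 4.2 with $\mathfrak h_1=\theta\mathfrak h_x$, $Y=\alpha$, $\mathfrak e$ a complement of $\mathfrak s$ in $\mathfrak h_x$, and
$$\Phi(z,Z,t)(Z')=\langle\eta(z,Z,t),\theta Z'\rangle .$$
We have $\Phi(z,0,0)=0$ because $\zeta_z\perp\mathfrak h_x$ and $\theta\zeta_z=-\zeta_z$. Also $\eta$ is always orthogonal to $\mathfrak s$, and $\mathfrak h_1=\mathfrak s\oplus\theta\mathfrak e$. So the first condition holds.

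The derivative $\partial_Z\Phi(z,0,0)$ is the form $-\langle\zeta_z,[Z,\theta Z']\rangle$. Applying $\theta$ shows that it is symmetric. At $z=0$ it equals
$$
-([Z,\theta Z']v_x,v_x)=(\theta Z'v_x,\theta Zv_x),
$$
which is positive definite on $\mathfrak e$. So nilpotence of $\alpha+i\beta$ would give $\langle\alpha,\alpha\rangle=0$, which is false.

(2) The element $\alpha=\alpha_Y$ is orthogonal to $\mathfrak h$. It is also orthogonal to $[\mathfrak h,Y]$. Indeed $[\mathfrak h\cap\mathfrak p,Y]\subset\mathfrak k$, and for $Z\in\mathfrak k_H$ we have $([Z,Y]v,Yv)=(ZYv,Yv)=0$.

Let $\mathfrak s$ be the centralizer of $Y$ in $\mathfrak h$; it is $\theta$-stable. Apply Lemma 4.2 with $\mathfrak h_1=\mathfrak h$, $\mathfrak e$ a complement of $\mathfrak s$ in $\mathfrak h$, and
$$
\Phi(z,Z,t)(Z')=\Big\langle\operatorname{Ad}(e^Z)\zeta_z,\ \frac{e^{-t\operatorname{ad}Y}-1}{t}\,\theta Z'\Big\rangle .
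$$
Then $\Phi(z,0,0)=0$ and $t\Phi(Z')=\langle\eta,\theta Z'\rangle$, while $\eta\perp\mathfrak s$ always. So the first condition holds.

The derivative is $-\langle\zeta_z,[Z,[\theta Z',Y]]\rangle$. The form $\langle\zeta_z,[Z,[Z',Y]]\rangle$ on $\mathfrak h$ is $\theta$-invariant, and it is symmetric because $\zeta_z\perp[\mathfrak h,Y]$. So the derivative is symmetric. At $z=0$ it equals
$$([\theta Z',Y]v,[\theta Z,Y]v).$$
This is positive definite on $\mathfrak e$, since $[\mathfrak h,Y]\subset\mathfrak h^\perp$ and $\mathfrak h\cap\mathfrak h^\perp=0$. So nilpotence would give $0=\langle\alpha_Y,Y\rangle=|Yv|^2$, which is false. ∎

The last lemma of this section will be used at infinity.

**Lemma 4.4.** *Let $\mathfrak h'$ be a real spherical algebraic subalgebra, and let $\psi'$ be the differential of a real algebraic homomorphism $\mathbf H'\to\mathbb G_a$. Let $Z\in\operatorname{Ad}(G)\mathfrak a$ satisfy $[Z,\mathfrak h']\subset\ker\psi'$. If $\xi\in\mathfrak p_{\mathbb C}$ is nilpotent and orthogonal to $\ker\psi'$, then $\langle\xi,Z\rangle=0$.*

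*Proof.* The group $e^{\mathbb RZ}$ permutes the finitely many double cosets $H'g_jP$, so it preserves each. Hence there are $Z_j\in\operatorname{Lie}P$ with $Z-\operatorname{Ad}(g_j)Z_j\in\mathfrak h'$.

Let $\mathbf S$ be the torus generated by $Z$. Extend $\psi'$ to $\mathbf H'\mathbf S$, trivially on $\mathbf S$. The nilpotent part of $\operatorname{Ad}(g_j)Z_j$ lies in $\mathfrak h'$, so we may take $Z_j$ semisimple. Since $\psi'$ kills semisimple elements, $Z-\operatorname{Ad}(g_j)Z_j\in\ker\psi'$.

Let $\zeta\in\mathfrak p$ be orthogonal to $\ker\psi'$. Write $\zeta=\operatorname{Ad}(k)\lambda$ with $\lambda\in\mathfrak a$ and $k=hg_jp\in K$. Since $\operatorname{Ad}(h)Z-Z\in\ker\psi'$,
$$
\langle\zeta,Z\rangle=\langle\zeta,\operatorname{Ad}(hg_j)Z_j\rangle=\langle\lambda,Z_j\rangle .
$$
Thus $\langle\zeta,Z\rangle$ is a root of the polynomial $\prod_{j}\prod_{w\in W}(t-\langle w\lambda,Z_j\rangle)$.

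By Chevalley's restriction theorem, the non-leading coefficients of this polynomial are $K$-invariant polynomials in $\zeta$ without constant term. The resulting polynomial identity extends to complex $\zeta\perp\ker\psi'$. At the nilpotent element $\xi$, all these coefficients vanish. ∎

## 5. The weighted estimate

Let $X^\circ\subset X$ be open and $K$-stable. Let $r:X^\circ\to(0,1]$ and $\tau:X^\circ\to\mathbb R$ be smooth and $K$-invariant, with $\tau$ proper. Put $\alpha=r\nabla\tau$, and assume
$$
\nabla r,\quad\alpha,\quad r\,e_j\alpha\quad\text{are bounded.}\tag{5.1}
$$

A *section* is a $K$-equivariant $E^\bullet$-valued function $u$ on the preimage of $X^\circ$ in $G$, with $u(gh)=\chi(h)u(g)$. We write $\|u\|$ for the $L^2$ norm of $|u|$ on $X^\circ$.

A *weight* is a smooth function $F:\mathbb R\to\mathbb R$ with $F'\ge1$ and $|F''|\le1$. In degree $q$ put
$$
D=r^{q+1}e^{-F(\tau)}\circ d\circ e^{F(\tau)}r^{-q}=r\,d+F'(\tau)\sigma(\alpha)-q\,\sigma(\nabla r).
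$$
Then $D^2=0$. Let $D^*$ be the formal adjoint and $\mathcal D=D+D^*$. Regarded as an operator on an open subset of $K\backslash G$, $\mathcal D$ is elliptic.

**Lemma 5.1.** *The operator $\mathcal D$ is essentially self-adjoint on smooth sections with compact support in $X^\circ$. Let $f$ be a smooth section of degree $q$ in the range of its closure, with $Df=0$. Then $f=Du$ for a smooth $L^2$ section $u$ of degree $q-1$ with $D^*u=0$.*

*Proof.* Let $\phi\in C_c^\infty(\mathbb R)$ equal $1$ near $0$. The cutoffs $\phi(\tau/n)$ have compact support, and their commutators with $\mathcal D$ are $O(1/n)$. Together with elliptic regularity, this gives essential self-adjointness.

Write $f=\mathcal Du$; then $u$ is smooth. Approximate $u$ in the graph norm by compactly supported sections $u_n$. Since $Du_n\perp D^*u_n$, both sequences converge. Since also $f\perp D^*u_n$, we get $\|D^*u\|^2=(f,D^*u)=0$. Take the component of $u$ in degree $q-1$. ∎

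For $\xi\in\mathfrak p_{\mathbb C}$, let $\kappa(\xi)$ be the least singular value of $\sigma(\xi)+\sigma(\xi)^*$. It is continuous and positively homogeneous, and it vanishes only at nilpotent elements.

Give $\mathfrak h_x$ the Euclidean norm defined by $|Z|_x^2=r(x)^{-2}|Z_{\mathfrak p}|^2+|Z_{\mathfrak k}|^2$. For $\zeta\in\mathfrak p$ put
$$
c_x(\zeta)=\sup\big\{\,|r(x)^{-1}\langle\zeta,Z\rangle-\psi_x(Z)|\ :\ Z\in\mathfrak h_x,\ |Z|_x\le1\,\big\}.
$$
For $s>0$, call $(x,s)$ *$\delta$-elliptic* if
$$
\kappa\big(s\alpha(x)+i\zeta\big)+c_x(\zeta)\ge\delta(|\zeta|+s)\qquad\text{for all }\zeta\in\mathfrak p.\tag{5.2}
$$

**Lemma 5.2.** *For each $\delta>0$ there is $C$ with the following property. Let $F$ be a weight and $R\in[-\infty,\infty)$. Suppose $(x,F'(\tau(x)))$ is $\delta$-elliptic whenever $\tau(x)\ge R$. Then for all $u$ in the domain of $\mathcal D$,*
$$
\int_{\tau\ge R+1}F'(\tau)^2|u|^2\le C\big(\|\mathcal Du\|^2+\|u\|^2\big).
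$$

*Proof.* We may assume $u$ is smooth with compact support. All constants below are independent of $x$ and $F$.

Fix $x=gH$ with $\tau(x)\ge R$, and put $s=F'(\tau(x))$. The function $U(g')=u(g'^{-1}g)$ is a section of a homogeneous bundle on $G/K$. For $Z\in\mathfrak h_x$ it satisfies $U(e^{tZ}g')=e^{it\psi_x(Z)}U(g')$. Write the derivative of this identity as $(Z^\dagger-i\psi_x(Z))U=0$.

Use the chart $g'=\exp(r(x)y)$, with $y\in\mathfrak p$ and $|y|<\varepsilon$. The vector field of $Z_{\mathfrak k}$ is linear in $y$. So for $|Z|_x\le1$,
$$
Z^\dagger=\partial_{Z_{\mathfrak p}/r(x)}+O(\varepsilon)\,\partial+O(1).
$$
By (5.1), in the same chart,
$$\mathcal D=\mathcal D_0+O(\varepsilon)\,\partial+O(\varepsilon s)+O(1).$$
Here $\mathcal D_0$ has constant coefficients and full symbol $\sigma(\xi)+\sigma(\xi)^*$, with $\xi=s\alpha(x)+i\zeta$.

Let $Z_l$ be an orthonormal basis of $\mathfrak h_x$. By (5.2) and Plancherel's theorem, the constant coefficient system formed by $\mathcal D_0$ and the operators $\partial_{(Z_l)_{\mathfrak p}/r(x)}-i\psi_x(Z_l)$ controls $\|\partial U'\|+s\|U'\|$, for compactly supported $U'$. For small $\varepsilon=\varepsilon(\delta)$, the $O(\varepsilon)$ terms can be absorbed. Apply this to $U$ multiplied by a fixed cutoff. We obtain
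$$
s^2\int_{|y|<\varepsilon/2}|u|^2(e^{-r(x)y}x)\,dy\le C'\int_{|y|<\varepsilon}\big(|\mathcal Du|^2+|u|^2\big)(e^{-r(x)y}x)\,dy .
$$

On these balls, $r$ and $F'(\tau)$ vary by a factor at most $2$, and $\tau$ varies by at most $1$. Substitute $y'=r(x)y$ and integrate over $\{\tau(x)\ge R\}$. For fixed $y'$, substitute $x'=e^{-y'}x$; the Jacobian is bounded above and below. Fubini's theorem gives the assertion. ∎

## 6. Proof of Theorem B

Take $X^\circ=X$ and $r=1$. There are $H$-fixed vectors $v_1,v_2$ such that
$$\tau(x)=\log|v_{1,x}|-\log|v_{2,x}|$$
is proper and bounded below. To see this, embed $\mathbf G/\mathbf H$ as the orbit of a vector $v_0$. Let the coordinates of $v_{2,x}$ be a basis of a $G$-stable space of generators for the ideal of the boundary in the orbit closure. Let $v_1=(1,v_0)^{\otimes n}$ with $n$ large. Condition (5.1) follows from (2.1).

**Proposition 6.1.** *For any $\tau$ of this form there is $\delta>0$ with the following property. For every $S\ge1$ there is $R(S)$ such that $(x,s)$ is $\delta$-elliptic whenever $\tau(x)\ge R(S)$ and $1\le s\le S$.*

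*Proof.* Suppose not. Then there are $S_n$ and triples $(x_n,s_n,\zeta_n)$ violating (5.2) for $\delta=1/n$, with
$$1\le s_n\le S_n,\qquad\tau(x_n)\ge n(1+\log S_n).$$
Put $t_n=|\zeta_n|+s_n$. Passing to a subsequence,
$$
(s_n,\zeta_n)/t_n\to(s,\beta),\qquad\alpha(x_n)\to\alpha',\qquad\mathfrak h_{x_n}\to\mathfrak h'.
$$
Then $\xi=s\alpha'+i\beta$ is nilpotent. We have $s>0$, since otherwise $\beta$ would be a nonzero nilpotent element of $\mathfrak p$. Hence $\log t_n=o(\tau(x_n))$. Also $\alpha'\perp\mathfrak h'$, and $\psi_{x_n}/t_n$ converges to $\psi'=\langle\beta,\cdot\rangle|_{\mathfrak h'}$. Thus $\xi\perp\ker\psi'$.

By (F3) we may write $x_n=\omega_na_nx_0$ with $\omega_n\to\omega$, and $\mathfrak h'$ is real spherical.

The graph of $\psi'$ in $\mathfrak g\oplus\mathbb R$ lies in the closure of the $\mathbf G\times\mathbb G_m$-orbit of the graph of $\psi_{x_0}$. It is therefore a limit along an algebraic curve. So it is the Lie algebra of the flat limit of the corresponding subgroups of $\mathbf G\times\mathbb G_a$, which is smooth in characteristic zero. Hence $\mathfrak h'$ and $\psi'$ are algebraic.

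Let $b\in\Lambda^{\dim\mathfrak h}(\mathfrak g\oplus\mathbb R)$ represent the graph of $\psi_{x_0}$. We may assume that the lines through
$$(a_n,t_n^{-1})b,\qquad a_nv_{1,x_0},\qquad a_nv_{2,x_0}$$
converge to lines $\ell_0,\ell_1,\ell_2$. Consider the subspace
$$
L=\{\lambda\in\mathfrak a^*:\lambda(\log a_n)=o(\tau(x_n))\}.
$$
If two $\mathfrak a$-weights $\mu,\mu'$ occur in the same $\ell_j$, then $(\mu-\mu')(\log a_n)=O(1+\log t_n)$. So $\mu-\mu'\in L$. If $\mu_1$ occurs in $\ell_1$ and $\mu_2$ in $\ell_2$, then $(\mu_1-\mu_2)(\log a_n)=\tau(x_n)+O(1)$. So $\mu_1-\mu_2\notin L$.

Choose $Z_0\in\mathfrak a$ annihilated by $L$, with $(\mu_1-\mu_2)(Z_0)=1$. It preserves each $\ell_j$. Put $Z=\operatorname{Ad}(\omega)Z_0$. Then $[Z,\mathfrak h']\subset\ker\psi'$, and $\langle\alpha',Z\rangle=-1$ by (2.1). So $\operatorname{Re}\langle\xi,Z\rangle=-s\ne0$. This contradicts Lemma 4.4. ∎

*Proof of Theorem B.* Take $\delta$ from Proposition 6.1 and $C$ from Lemma 5.2. Fix $s_0\ge1$ with $s_0^2\ge2C$, and put $R_0=R(s_0)+1$. For each $S\ge s_0$, choose a weight $F$ such that:

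* $F(t)=s_0t$ for $t\le\max(R(S),R_0+1)$;
* $s_0\le F'\le S$ everywhere;
* $F'(t)=S$ for large $t$.

Lemma 5.2 applies with $R=R(s_0)$ and gives
$$
\|u\|^2\le\|\mathcal Du\|^2+2\int_{\tau\le R_0}|u|^2.\tag{6.1}
$$
By interior elliptic estimates and Rellich's lemma, $\mathcal D$ is Fredholm.

On $\{\tau<R_0+1\}$ the operator $\mathcal D$ does not depend on $S$. Restricting $L^2$ solutions of $\mathcal Du=0$ from this set to $\{\tau\le R_0\}$ is a compact operator. So (6.1) bounds $\dim\ker\mathcal D$ by a number $n_0$ independent of $S$.

The function $e^\tau$ is proper and semialgebraic. By Łojasiewicz's inequality, each element of $\mathcal U_H$ lies in $e^{S\tau}L^2$ for large $S$, and elements of $e^{S\tau}L^2$ are tempered.

Take $n_0+1$ cocycles in $C^q(\mathcal U_H)$ and choose $S$ large. Some nontrivial linear combination $f$ of them satisfies $e^{-F(\tau)}f\perp\ker\mathcal D$. Then $e^{-F(\tau)}f$ lies in the range of $\mathcal D$. By Lemma 5.1, $f$ is a coboundary in $C(\mathcal A_H)$.

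Lemma 3.3 now gives $\dim H^q(\mathfrak h,K_H;(V^\infty\otimes\chi)')\le n_0$. Theorem B follows from (F5). ∎

## 7. Proof of Theorem A

### (1) implies (3)

By §2 we may assume $\chi=1$ and $\psi=0$.

*Step 1: reduction to flat sections.* Evaluation at the identity gives an $(\mathfrak h,K_H)$-equivariant map $C(\mathcal A)\to\mathcal P_\bullet^*$, where $*$ denotes the algebraic dual. It maps the diagram (3.1) to
$$
(\mathcal P_\bullet^*)^{\mathfrak h,K_H}\to\operatorname{Tot}C^\bullet(\mathfrak h,K_H;\mathcal P_\bullet^*)\leftarrow C^\bullet(\mathfrak h,K_H;V^*).
$$
On the right-hand terms it induces the transpose of the comparison map.

By Poincaré–Birkhoff–Witt,
$$\mathcal P_q\cong U(\mathfrak h)\otimes_{U(\mathfrak k_H)}(S(\mathfrak q)\otimes E_q)$$
is a projective $(\mathfrak h,K_H)$-module. So both arrows in the new diagram are quasi-isomorphisms.

By Mostow's decomposition, sections on $X$ are $K_H$-equivariant functions on $\mathfrak q$. The map $C(\mathcal A_H)\to(\mathcal P_\bullet^*)^{\mathfrak h,K_H}$ is Taylor expansion at $0\in\mathfrak q$. By Borel's lemma it is onto, even on $C(\mathcal U_H)$. Its kernel $C(\mathcal A_H)_\flat$ consists of the sections that are flat along the core.

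By Lemma 3.3 and the five lemma, $C(\mathcal U_H)_\flat\to C(\mathcal A_H)_\flat$ is a quasi-isomorphism. It therefore suffices to prove:

$(*)$ *Every cocycle in $C(\mathcal U_H)_\flat$ is a coboundary in $C(\mathcal A_H)_\flat$.*

Indeed, $(*)$ shows that both flat complexes are acyclic. So the transpose of the comparison map is bijective. By Theorem B and (F5), so is the comparison map itself.

*Step 2: uniform ellipticity.* Let $X^\circ$ be the complement of the core. With $\varphi$ as in §4, put
$$
r=(1-\varphi^{-1})^{1/2},\qquad\tau=\log(\varphi-1).
$$
Then $\tau:X^\circ\to\mathbb R$ is proper, and
$$\alpha=r^{-1}\nabla\log\varphi,\qquad\nabla r=\frac{\alpha}{2\varphi},\qquad r\,e_j\alpha=e_j\nabla\log\varphi-(e_jr)\alpha .$$
Near the core, at $x=e^YH$, we have
$$
r^2=2|Yv|^2+O(|Y|^3),\qquad\nabla\varphi=-4\alpha_Y+O(|Y|^2).\tag{7.1}
$$
So (5.1) holds.

We claim that there is $\delta>0$ such that all $(x,s)\in X^\circ\times\mathbb R_{>0}$ are $\delta$-elliptic. Since $\psi=0$, condition (5.2) is homogeneous in $(s,\zeta)$. If the claim fails, there are $(x_n,s_n,\zeta_n)$ with $|\zeta_n|+s_n=1$ for which the left side of (5.2) tends to $0$. We may assume $(s_n,\zeta_n)\to(s,\beta)$. As before, $s>0$. After passing to a subsequence, there are three cases.

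* *The points $x_n$ leave every compact subset of $X$.* Then $r(x_n)\to1$ and $\alpha=(2/r)\nabla\log|v_x|$. By homogeneity, this contradicts Proposition 6.1 for the function $\log|v_x|$.

* *The points $x_n$ converge to $x\in X^\circ$.* Then $\beta\perp\mathfrak h_x$ and $s\alpha(x)+i\beta$ is nilpotent. This contradicts Proposition 4.3(1).

* *The points $x_n$ approach the core.* Using $K$, we may assume $x_n=e^{Y_n}H$. By (7.1), we may also assume $Y_n/r(x_n)\to Y\ne0$, and then $\alpha(x_n)\to-4\alpha_Y$. The elements
$$r(x_n)\operatorname{Ad}(e^{Y_n})Z\ \ (Z\in\mathfrak h),\qquad\operatorname{Ad}(e^{Y_n})Z\ \ (Z\in\mathfrak k_H)$$
are bounded for $|\cdot|_{x_n}$. Testing $c_{x_n}(\zeta_n)\to0$ on them gives $\beta\perp\mathfrak h$ and $\beta\perp[\mathfrak k_H,Y]$. Since $[\mathfrak h\cap\mathfrak p,Y]\subset\mathfrak k$, we get $\beta\perp[\mathfrak h,Y]$. This contradicts Proposition 4.3(2).

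This proves the claim. By Lemma 5.2 with $R=-\infty$, there is $s_0$ such that $\|u\|\le\|\mathcal Du\|$ for every weight with $F'\ge s_0$. For these weights the self-adjoint operator $\mathcal D$ is invertible.

*Step 3: proof of $(*)$.* Let $f\in C^q(\mathcal U_H)_\flat$ be a cocycle. Near the core, $\tau=2\log r+O(1)$, and $f=O(r^n)$ for all $n$. So $r^qe^{-s\tau}f\in L^2$ for all large $s$. Fix such an $s\ge s_0$.

Let $\phi$ be a smooth increasing step function, equal to $0$ on $(-\infty,0]$ and to $1$ on $[2,\infty)$, with $\phi'\le1$. Define a weight by
$$F'(t)=s+\sum_{j\ge1}\phi(t_j-t),\qquad F(0)=0.$$
If $t_j\to-\infty$ fast enough, then $\tilde f=r^qe^{-F(\tau)}f\in L^2$. Indeed, by dominated convergence we can choose $t_j$ so that the $j$-th summand increases $\|\tilde f\|^2$ by at most $2^{-j}$.

Lemma 5.1 gives a smooth $\tilde u\in L^2$ with $D\tilde u=\tilde f$ and $D^*\tilde u=0$. Put $u=r^{1-q}e^{F(\tau)}\tilde u$. Then $du=f$ on $X^\circ$, and $u$ is tempered at infinity. Since $F'(t)\to\infty$ as $t\to-\infty$, we have $r^{-n}u\in L^2$ near the core for every $n$.

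Moreover $(d+d^*+b)u=f$, where $b$ has order zero and each of its derivatives is bounded by a power of $r^{-1}$. Together with $K$-equivariance, this is an elliptic system on $X$. Interior estimates on balls of radius comparable to $r$ lose only powers of $r$. So every derivative of $u$ is $O(r^n)$ for every $n$.

Hence $u$, extended by zero across the core, lies in $C(\mathcal A_H)_\flat$ and satisfies $du=f$. This proves $(*)$.

### (3) implies (2)

The space $H_0(\mathfrak h,V^\infty)$ is finite-dimensional, hence Hausdorff. So every linear form on it is continuous.

### (2) implies (1)

Suppose $H$ is not real spherical. We first find $V$ with $\dim V/\mathfrak hV=\infty$; compare [KO].

By Rosenlicht's theorem, the affine variety $\mathbf G/\mathbf H$ carries a nonconstant real $P$-invariant rational function. Its denominators form a locally finite $P$-module. Take an orthonormal basis of a finite-dimensional $M$-stable space of $AN$-eigenvectors of one weight in this module. The sum of their squares is a nonzero denominator and a $P$-eigenfunction.

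So there are non-proportional real regular $P$-eigenfunctions $f_1,f_2$ with the same character. The continuous functions $|f_1|^t|f_2|^{1-t}$, $0<t<1$, give infinitely many independent $H$-invariant forms on a single principal series $V$.

Choose $u_n\in V$ linearly independent modulo $\mathfrak hV$. Rescale them so that $u_n\to0$ in $V^\infty$. An invariant linear form with $\ell(u_n)=1$ for all $n$ is discontinuous. ∎

## 8. Proofs of Theorem C and Corollary D

*Proof of Theorem C.* Let $H\subset\mathrm{SL}_2(\mathbb R)^3$ be the connected group acting on $(\mathbb P^1)^3$ by
$$
x_j\mapsto ax_j+c_j,\qquad a>0,\quad c_1+c_2+c_3=0 .
$$
Its complexification has the open orbit $\{x\in\mathbb C^3:x_1+x_2+x_3\ne0\}$. So $H$ is spherical.

Any maximal compact subgroup $K$ is the stabilizer of a triple $(z_1,z_2,z_3)$ of points in the upper half-plane $\mathbb H$. By symmetry, assume that $\operatorname{Im}z_3$ is the smallest imaginary part. Identify $G/K$ with $\mathbb H\times\mathbb H\times\overline{\mathbb H}$, where $\overline{\mathbb H}$ is the lower half-plane, with base point $o=(z_1,z_2,\bar z_3)$.

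Let $V$ be the space of finite-order functionals at $o$ on holomorphic $3$-forms. It is an irreducible Harish-Chandra module, namely a tensor product of three discrete series of weight $\pm2$. Its algebraic dual is the space of formal $3$-forms at $o$. The form
$$
\Omega=\frac{dx_1\wedge dx_2\wedge dx_3}{(x_1+x_2+x_3)^3}
$$
is $\mathfrak h$-invariant. It is holomorphic at $o$, because $\operatorname{Im}(z_1+z_2+\bar z_3)>0$. So it defines an $\mathfrak h$-invariant linear form $\ell$ on $V$.

Let $u_0\in V$ be evaluation at $o$. If $\ell$ were continuous, then $g\mapsto\ell(gu_0)$ would define a holomorphic $3$-form on all of $G/K$ with the same Taylor series as $\Omega$. This is impossible, because $x_1+x_2+x_3$ has zeros in $\mathbb H\times\mathbb H\times\overline{\mathbb H}$. ∎

*Proof of Corollary D.* Apply Theorem A to $\operatorname{diag}G'\subset G\times G'$ and the module $V\boxtimes V'^\vee$. Its globalization is $V^\infty\widehat\otimes(V'^\vee)^\infty$. The two Ext groups are the duals of the two relative homology groups in (1.1). In degree $0$, continuous invariant forms on this tensor product are the same as continuous intertwining operators $V^\infty\to V'^\infty$ [WZ, §2]. ∎
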